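\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\C{\mathbb C}\def\A{\mathbb A}
\def\cO{\mathcal O}\def\fa{\mathfrak a}\def\fj{\mathfrak j}
\def\wt{\widetilde}\def\wh{\widehat}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Orth}{O}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}\DeclareMathOperator{\Ind}{Ind}
\newcommand{\disc}{\mathrm{disc}}

\begin{document}
\title[Functoriality for metaplectic covers]{Global functoriality for metaplectic covers of classical groups: the image of the transfer}
\author{Claude}
\date{Autonomous unpublished manuscript}

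\begin{abstract}
We consider the metaplectic covers of degree $m\geq3$ of the split symplectic and special orthogonal groups ($m\not\equiv2\bmod4$ in the orthogonal case). We prove that every genuine representation in the discrete spectrum, generic or not, transfers to a general linear group, and that the transfer is a discrete Arthur parameter subject to an explicit local condition. We obtain a partial converse and, for the symplectic covers of every even degree, a formula for the character of each fiber of the transfer.
\end{abstract}
\maketitle

\section*{Introduction}

Let $F$ be a number field, $\A$ its adele ring, and $G$ one of the split groups $\Sp_{2n}$, $\SO_{2n+1}$, $\SO_{2n}$ other than $\SO_2$. Cai, Friedberg and Kaplan \cite[Theorem~0.1]{CFK} showed that each cuspidal representation of $G(\A)$, and also of a split general spin group, has a weak functorial transfer to a general linear group. Their method does not identify the image. For $G$ the image and the fibers are described by Arthur \cite{Ar13}, whose remaining hypotheses have been removed in the preprints \cite{AGIKMS,HD}.

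Here we establish the transfer, and study its image, for the metaplectic covers of $G$. Let $m\geq3$ and assume that $F$ contains the group $\mu_m$ of all $m$-th roots of unity; thus $F$ is totally imaginary. Let $\wt G$ be the $m$-fold cover of $G$ obtained by restricting Matsumoto's cover of the ambient special linear group. If $G$ is orthogonal we assume $m\not\equiv2\pmod4$. (For odd $r$, the covers of degrees $2r$ and $r$ differ by a double cover which splits over the spin group.) Put $r=m/\gcd(m,2)$. The dual group $\wh G\subset\GL_N(\C)$ of $\wt G$ is that of the following split group $G^\flat$:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{|c||ccc|}\hline
G&\Sp_{2n}&\SO_{2n+1}&\SO_{2n}\\\hline
G^\flat,\ m\text{ odd}&\Sp_{2n}&\SO_{2n+1}&\SO_{2n}\\
G^\flat,\ m\text{ even}&\SO_{2n+1}&\Sp_{2n}&\SO_{2n}\\\hline
\end{array}
\]

A \emph{Speh representation} $\tau[d]$ is the discrete automorphic representation of $\GL_{kd}(\A)$ attached to a unitary cuspidal representation $\tau$ of $\GL_k(\A)$ \cite{MW89}. If it is self-dual, it is of orthogonal or of symplectic type. A \emph{parameter} for $G^\flat$ is a self-dual isobaric sum of Speh representations on $\GL_N(\A)$, with trivial central character, in which the self-dual summands of type opposite to $\wh G$ have even multiplicity. It is \emph{discrete} if its summands are distinct, self-dual and of the type of $\wh G$.

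At a place $v$, the Grothendieck groups of all the $\GL_k(F_v)$ form a polynomial ring in the essentially square-integrable representations. Let $\mathcal I_v$ be the prime ideal generated by those whose central character is nontrivial on $\mu_r$. We call a representation \emph{relevant} if it does not lie in $\mathcal I_v$. A generic representation $\delta_1\times\dots\times\delta_k$ is thus relevant exactly when $\mu_r$ acts trivially on every $\delta_i$. Our main result is the following.

\begin{theorem}\label{thm:main}
Every irreducible genuine representation $\pi$ in the discrete spectrum of $\wt G(\A)$, in particular every cuspidal one, has a weak functorial transfer $\Pi$ to $\GL_N(\A)$ which is a discrete parameter for $G^\flat$. All the local components of $\Pi$ are relevant.
\end{theorem}

In the opposite direction we prove:

\begin{theorem}\label{thm:converse}
Let $\Pi$ be a discrete parameter for $G^\flat$ with cuspidal summands and relevant local components. Suppose that at some finite place, $\Pi_v$ is the transfer of a discrete series $L$-packet. Then $\Pi$ is the weak transfer of a genuine cuspidal representation of $\wt G(\A)$.
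\end{theorem}

For a discrete parameter $\phi$, let $L^2_\phi$ be the part of the genuine discrete spectrum with transfer $\phi$. Arthur attaches to $\phi$ a sign $\epsilon(\phi)$ and stable characters $\Theta_{\phi_v}$; see \S~\ref{sec:tf}. The local transfer $f_v\mapsto f_v^H$ used below is constructed at all places in \S~\ref{sec:local}.

\begin{theorem}\label{thm:fiber}
Suppose $\wh G=\Sp_{2n}(\C)$, for instance $G=\Sp_{2n}$ with $m$ even. For a discrete parameter $\phi$ with $\ell$ summands and any test function $f=\otimes f_v$,
\[
\tr(f\mid L^2_\phi)=2^{-\ell}\sum_{\phi=\phi'\boxplus\phi''}\epsilon(\phi')\epsilon(\phi'')\prod_v(\Theta_{\phi'_v}\otimes\Theta_{\phi''_v})(f_v^H).
\]
The sum is over ordered decompositions, of dimensions $2n',2n''\geq0$, and $H=\SO_{2n'+1}\times\SO_{2n''+1}$.
\end{theorem}

By the linear independence of characters, this formula determines all multiplicities in $L^2_\phi$. We do not, however, decompose its local factors into irreducible characters, so we do not construct local $A$-packets. Nor do we treat covers of general spin groups or of non-split groups. Unlike \cite{CFK}, we rely on the trace formula and on \cite{Ar13}.

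For the double cover of $\Sp_{2n}$ the theory goes back to Shimura and Waldspurger. In general rank the analogue of Theorem~\ref{thm:main} is due to Gan and Ichino \cite{GI}, by the theta correspondence, and the trace formula was stabilized by W.-W.~Li \cite{Li11,Li21}. For higher covers of general linear groups, see Flicker \cite{Fl80} and Flicker--Kazhdan \cite{FK}. For higher covers of $\Sp_{2n}$, Kaplan \cite{Ka} formulated the lift to $\GL_N$ and developed a doubling theory aimed at it, which is conditional when $m>2$. Stable conjugacy on these covers was studied by Li \cite{Li20}, from whom we take the use of $\SL_2$ over an extension field. Relevance is modeled on Badulescu's condition for inner forms of $\GL_k$ \cite{Ba}.

The proof has three parts. We first stabilize the regular elliptic terms of the trace formula of $\wt G$. We then pass to the discrete part without comparing any weighted orbital integrals. For this we combine the regular functions of Flicker and Labesse \cite{Fl90,La} with multipliers in the manner of Beuzart-Plessis, Liu, Zhang and Zhu \cite{BLZZ}. The continuous spectrum leaves a residue, which we stabilize by a counting argument akin to \cite{Ar99}. Finally we exclude non-discrete parameters by positivity on a larger group. This last idea comes from \cite[Ch.~5]{Ar13}. In our situation it requires no local intertwining relation on the cover.

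\section{The groups}\label{sec:groups}

Let $V$ have a basis $e_{\pm1},\dots,e_{\pm n}$, together with $e_0$ if $\dim V$ is odd. Give $V$ the alternating or symmetric form with $(e_i,e_{-i})=1$ for $i\geq0$ and $(e_i,e_j)=0$ for $i+j\neq0$. Then $G=\Sp(V)$ or $\SO(V)$. We embed $\mu_m$ in $\C^\times$. The $m$-th Hilbert symbol of an \'etale algebra $E$ is written $(\,,)_E$ or $(\,,)_m$, and the quadratic one $(\,,)_2$.

We recall some properties of the cover $\wt{\SL}(V)$ from \cite[\S~0]{KP}. Unipotent elements have canonical lifts. These agree with the splitting over $F$ and, at almost all places, with the splitting over the stabilizer of any lattice. Over $\C$ the cover splits. The special linear groups of complementary subspaces commute in the cover. The group $\GL(V)$ acts on it, and if an \'etale algebra $E$ acts on $V$ with rank one, then \cite[Proposition~0.1.5]{KP}
\begin{equation}\label{eq:comm}
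z\wt\gamma z^{-1}=(\gamma,z)_E^{\pm1}\,\wt\gamma\qquad(z,\gamma\in E^\times,\ \det\gamma=1).
\end{equation}
The sign is a fixed convention and plays no role.

A Levi subgroup of $G$ has the form $\prod\GL_{k_i}\times G_0$, where we count $\SO_2$ as $\GL_1$. Its factors commute in $\wt G$, and $\wt{\GL}_k$ is always the cover restricted from $\wt{\Sp}_{2k}$. We admit $G=\GL_n$ as an auxiliary case, with $G^\flat=\GL_n$.

Let $T$ be the diagonal torus, $\wh T=(\C^\times)^n$, and $\Phi\subset\Z^n$ the roots of $\wh G$ with the usual positive system $\Phi^+$. Let $W$ be the group of signed permutations (of permutations if $G=\GL_n$). The Weyl group of a group $L$ with maximal torus $T$ is denoted $W_L$.

Fix a nontrivial character $\psi$ of $F\backslash\A$. If $m\equiv2\pmod4$ let $\vartheta$ be its Weil factor, so that $\vartheta(ab)=\vartheta(a)\vartheta(b)(a,b)_2$. Otherwise put $\vartheta=1$. Let $x(u),y(u)$ be the upper and lower unipotent elements of $\wt{\SL}_2$, and set $w(u)=x(u)y(-u^{-1})x(u)$ and $h(u)=w(u)w(-1)$. Write $h_i$ for $h$ on the plane $(e_i,e_{-i})$. Then
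\[
\fj(d)=\prod_i\vartheta(d_i)h_i(d_i^r),\qquad d\in(F_v^\times)^n,
\]
is a $W$-equivariant homomorphism into the center of $\wt T\times_{\mu_m}\C^\times$. A genuine unramified representation of $\wt T$ is determined by the point $z\in\wh T$ such that $\fj(\varpi^y)$ acts by $z^y$, $y\in\Z^n$. This defines Satake parameters.

The Gindikin--Karpelevich factors \cite{Mc} are then $\mathbf c(z^\alpha)$, $\alpha\in\Phi$, where
\[
\mathbf c(t)=(1-q^{-1}t^{-1})/(1-t^{-1}).
\]
Indeed the argument of $\mathbf c$ is a constant multiple of $z^\alpha$, and the pole lies on the fixed locus of the reflection. This forces the constant to be $1$ unless $\alpha$ is a short root of $\SO_{2n+1}(\C)$. That case is the definition when $G=\Sp_{2n}$. When $G=\SO_{2n+1}$ and $4\mid m$, the element $h(t)$ of the root $\SL_2$ equals $(t,-4)_m^{\pm1}h_i(t^2)$ by \eqref{eq:comm}. The symbol is trivial at $t=\varpi^{r/2}$, because $-4=(1+\sqrt{-1})^4$.

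We identify infinitesimal characters which are $W$-conjugate at each embedding $F\to\C$. On a cover we always \emph{multiply the infinitesimal character by $r$}.

\begin{definition}
An automorphic representation $\Pi$ of $\GL_N(\A)$ is a weak functorial transfer of $\pi$ if the inclusion $\wh G\subset\GL_N(\C)$ carries the infinitesimal character of $\pi$, and almost all of its Satake parameters, to those of $\Pi$.
\end{definition}

For a root subsystem $\Phi'\subset\Phi$, let $H(\Phi')$ be the split group with maximal torus $T$ and coroots $\Phi'$. For $s\in\wh T$ put $\Phi'_s=\{\alpha\in\Phi':s^\alpha=1\}$. If $s\in\{\pm1\}^n$ has $n'$ entries $1$ and $n''$ entries $-1$, then $H_s=H(\Phi_s)$ is isomorphic to
\[
H_{n',n''}=\Sp_{2n'}\times\SO_{2n''},\quad\SO_{2n'+1}\times\SO_{2n''+1},\quad\SO_{2n'}\times\SO_{2n''}
\]
for $G^\flat=\Sp_{2n},\SO_{2n+1},\SO_{2n}$ respectively. Groups with a factor $\SO_2$ are omitted from all global sums. We put $o_H=2^j$, where $j$ is the number of nontrivial even orthogonal factors of $H$.

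\section{The trace formula}\label{sec:tf}

Test functions are smooth, compactly supported, $K$-finite at infinity and anti-genuine on covers, and they carry a Haar measure. On an even orthogonal group they are invariant under the reflection $e_n\leftrightarrow e_{-n}$, except at one auxiliary place $v_0$. Orbital integrals are normalized by the square root of the Weyl discriminant. We write $f_M$ for a constant term and $1_K$ for the unit of the spherical Hecke algebra.

Let $L$ be one of our covers or a split linear group. The discrete part of its trace formula is
\begin{equation}\label{eq:Idisc}
I_\disc^L(f)=\sum_M\frac1{|W(M)|}\sum_{w\in W(M)_{\mathrm{reg}}}\frac{\tr(M(w)I_M(f))}{|\det(w-1)|}=\sum_\pi a^L(\pi)\tr\pi(f).
\end{equation}
Here $M$ runs over the classes of Levi subgroups, $I_M$ is induced from the discrete spectrum of $M$, and $w\mapsto M(w)$ is the unitary action of $W(M)$ by intertwining operators. We use two results of \cite{Ar82}, extended to covers by Li \cite{Li13} on the basis of \cite{MW95}.

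\begin{enumerate}[leftmargin=*,label=(T\arabic*)]
\item The terms $J^{\mathbf T}_\chi(f)$ of the coarse trace formula, indexed by cuspidal data $\chi$, are polynomials of bounded degree in the truncation parameter $\mathbf T$. If $f$ is supported where $\log\|g\|\leq R$ and $\mathbf T$ has distance at least $C(1+R)$ from the walls, then $J_\chi^{\mathbf T}(f)=\tr(\Lambda^{\mathbf T}\mathrm R_\chi(f))$. Here $\Lambda^{\mathbf T}$ is the truncation operator and $\mathrm R$ the regular representation.
\item At the base value of $\mathbf T$, $J_\chi(f)$ is the finite sum of absolutely convergent integrals
\[
\sum_{M\supset T}\frac{|W_M|}{|W_L|}\sum_{(\sigma,A)}\int_{i(\fa_M^L)^*}\tr\big(\mathcal M_M(\sigma,\lambda)\Ind(A)\Ind(\sigma_\lambda,f)\big)\,d\lambda .
\]
Here $\sum\tr(A\sigma(\cdot))$ is the part of \eqref{eq:Idisc} for $M$ which belongs to $\chi$, and $\mathcal M_M$ is Arthur's logarithmic derivative of intertwining operators.
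\end{enumerate}

For a linear group $H$, let $S^H_\disc$ be the stable part of $I^H_\disc$, and put $\mathbf S^H=S_\disc^H/(o_H|Z(\wh H)|)$ if $H$ is semisimple. Let $H$ be split symplectic or orthogonal. To a parameter $\phi$ attach the group $C_\phi$ with one factor $\Orth(\ell)$, $\Sp(\ell)$ or $\GL(\ell)$ for each summand of multiplicity $\ell$ which is of the type of $\wh H$, of the opposite type, or (up to duality) not self-dual. Arthur's stable multiplicity formula \cite[Corollary~3.4.3, Theorem~4.1.2]{Ar13} reads
\begin{equation}\label{eq:smf}
\mathbf S^H(f)=c_H\sum_\phi\frac{\sigma(C_\phi^\circ)}{|\pi_0(C_\phi)|}\,\epsilon(\phi)\prod_v\Theta_{\phi_v}(f_v),
\end{equation}
with $c_H=2$ for symplectic $H$ and $c_H=1$ otherwise. The sign $\epsilon(\phi)=\varepsilon_\phi(s_\phi)$ depends only on the multiplicities modulo $2$. If $\phi_v=\rho\oplus\phi_0\oplus\rho^\vee$, then $\Theta_{\phi_v}$ is induced from $\rho\otimes\Theta_{\phi_0}$. The constants $\sigma$ vanish on groups with infinite center. By \cite[Proposition~4.1.1]{Ar13}, on each component $C'$ of a complex reductive group $C$ they satisfy
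\begin{equation}\label{eq:ie}
\sum_{s}\frac{\sigma(C_s^\circ)}{|\pi_0(C_s\cap C^\circ)|}=\frac1{|W_{C^\circ}|}\sum_{w}\frac{\sgn(w)}{|\det(w-1)|}.
\end{equation}
The sums are over the elliptic $C^\circ$-classes in $C'$ and over the regular Weyl elements of $C'$, and $\sgn(w)$ is the parity of the number of positive roots made negative.

We now state the comparison from which the theorems will follow. Let $S$ be a large finite set of places, containing the infinite ones. Let $\Sigma$ be a finite set of at least two places outside $S$, such that no quadratic extension unramified outside $S$ splits at all of $\Sigma$. In \S~\ref{sec:iwahori} we define a weight $e(\pi_v)\geq0$ which replaces $\dim\pi_v^K$. Let $\xi=(\nu,(c_v)_{v\in\Sigma})$, where $\nu$ is an infinitesimal character and $c_v\in\wh T/W$. For a test function $f$ on $\wt G(F_S)$ put
\[
I_\xi(f)=\sum_\pi a^{\wt G}(\pi)\tr\pi_S(f)\prod_{v\in\Sigma}e(\pi_v).
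\]
The sum is over the $\pi$ unramified outside $S\cup\Sigma$ with infinitesimal character $\nu$ and cuspidal support $c_v$ at $v\in\Sigma$. Let $\mathbf S^H_\xi(f^H)$ be the corresponding part of $\mathbf S^H(f^H\otimes1_{K^S})$.

\begin{theorem}\label{thm:stab}
We have $I_\xi(f)=o_G\sum_{n'+n''=n}\mathbf S_\xi^{H}(f^H)$, where $H=H_{n',n''}$. For $G=\GL_n$, $I_\xi(f)$ is the $\xi$-part of $I^{\GL_n}_\disc(f^H\otimes1_{K^S})$.
\end{theorem}

\section{Local theory}\label{sec:local}

In \S~\ref{sec:not} and \S~\ref{sec:def} we define the transfer of test functions, and in \S~\ref{sec:exist} we prove its existence and the fundamental lemma. The last two subsections prepare the spectral arguments. Throughout, $F$ is a completion of our number field.

\subsection{Notation}\label{sec:not}
Let $P(t)=t^nP_0(t+t^{-1})$ be a monic separable polynomial of degree $2n$. Put $E=F[t]/P$, let $\gamma$ be the class of $t$, and set
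\[
\tau=\gamma+\gamma^{-1},\qquad X=\gamma^{-1}-\gamma,\qquad E_0=F[\tau].
\]
We write $x\mapsto\bar x$, $\mathrm N$ and $\sgn$ for the conjugation, norm and norm residue character of $E/E_0$, and $E^1=\ker\mathrm N$. For $G=\Sp_{2n},\SO_{2n},\SO_{2n+1}$ respectively, let
\[
b=\frac1{XP_0'(\tau)},\qquad\frac2{P_0'(\tau)},\qquad\frac{2(-1)^{n+1}P(-1)}{P_0'(\tau)}.
\]
For $a\in E_0^\times$ let $V_a$ be $E$ with the form $\tr_{E/F}(abx\bar y)$. If $\dim V$ is odd, we add a line so that $V_a$ has the discriminant of $V$. The classes in $G(F)$ with characteristic polynomial $P$ (a forced eigenvalue $1$ is always dropped) correspond to the $a\in E_0^\times/\mathrm NE^\times$ with $V_a\cong V$. Each $a$ gives $o_G$ classes, with centralizer $E^1$. We call these elements \emph{very regular}.

In the $E_0$-basis $(1,\gamma)$ of $E$, multiplication by $\gamma$ is $w(-1)x(\tau)\in\SL_2(E_0)$. Lifting each unipotent factor, we obtain a \emph{canonical lift} $\wt\gamma\in\wt{\SL}_F(E)$. It is multiplicative in $E$. It agrees with the rational splitting and, at good places where $\gamma$ is integral, with the splitting attached to the lattice $\cO[\gamma]$. Suppose $E=A\times A$, with idempotents $e,e'$, and $\gamma=(t,t^{-1})$. The Steinberg relations give $x(t)w(-1)x(t^{-1})=h(t)y(t)$, whence
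\begin{equation}\label{eq:split}
\wt\gamma=h(t)\quad\text{in the $A$-basis }(e,(t^{-1}-t)e').
\end{equation}

Assume $(\gamma,E^1)_E=1$. Let $O(P,a;f)$ be the orbital integral of $f$ at $j\wt\gamma j^{-1}$, where $j:V_a\to V$ is an isometry, and let it be $0$ if there is none. By \eqref{eq:comm}, replacing $a$ with $a\mathrm Nz$ multiplies it by $(\gamma,z)_E^{\pm1}$.

\subsection{Transfer of test functions}\label{sec:def}
A \emph{root} of $\gamma$ is a pair $(\varepsilon,\delta)\in E_0\times E^1$ with $\varepsilon^2=1$, such that $\gamma=\delta^m$ if $m$ is odd and $\gamma=\varepsilon\delta^r$ if $m$ is even. We attach to it a character of $E_0^\times$:
\[
\omega(a)=\begin{cases}\sgn(a''),\text{ where $a''$ is the part of $a$ on which $\varepsilon=-1$,}&m\text{ odd},\\
(\mathrm N(1+\delta),a)_2\,(\varepsilon,a)_m,&m\text{ even}.\end{cases}
\]

\begin{lemma}\label{lem:roots}
We have $\omega(\mathrm Nz)=(\gamma,z)_E$. If $E$ is a field, then $(\varepsilon,\delta)\mapsto\omega$ is a bijection from the roots of $\gamma$ onto the characters with this property. The same holds over a number field, with idele class characters.
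\end{lemma}
\begin{proof}
For odd $m$ both sides of the identity are $1$. For even $m$ use $(\delta^r,z)_m=(\delta,z)_2$ and $\mathrm N(1+\delta)=(1+\delta)^2/\delta$.

Let $E$ be a field. There are two such characters if $(\gamma,z/\bar z)_E=(\gamma^2,z)_E$ is trivial, that is, if $\gamma^2$ is an $m$-th power, and there are none otherwise. In the first case $\gamma=\beta^r$ with $\mathrm N\beta\in\mu_r$. Dividing $\beta$ by $\zeta\in\mu_m$ with $\zeta^2=\mathrm N\beta$ gives a root. Since $\mu_m\cap E^1\subset\{\pm1\}$, the only other root is $(-\varepsilon,\delta)$ for odd $m$ and $((-1)^r\varepsilon,-\delta)$ for even $m$. The two characters differ by $\sgn$. For even $m$ this follows from $\mathrm N(1-\delta^2)=-(\delta-\delta^{-1})^2$ and $(-1,a)_2=((-1)^r,a)_m$.
\end{proof}

Let $H=H_{n',n''}$ and let $\delta=(\delta',\delta'')\in H(F)$ have characteristic polynomials $Q',Q''$, with $Q=Q'Q''$. Take $E=F[\delta']\times F[\delta'']$ and $\varepsilon=(1,-1)$. These data define $\gamma$, $P$ and $\omega=\omega_\delta$. We only consider the dense set of $\delta$ for which $P$ is separable. Put
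\[
\Delta(\delta)=\begin{cases}\vartheta((-1)^{n''}Q(-1))^{2n-3},&m\equiv2\pmod4,\\
(-1,\sqrt{P(-1)})_m,&4\mid m,\ G\text{ orthogonal},\\1,&\text{otherwise.}\end{cases}
\]
In the second case $P(-1)$ is a square, because $Q''$ has trivial discriminant, and the choice of square root is immaterial. Define
\[
\Psi_f(\delta)=\Delta(\delta)\sum_{a\in E_0^\times/\mathrm NE^\times}\omega_\delta(a)O(P,a;f).
\]
We say that $f^H$ is a \emph{transfer} of $f$ if its stable orbital integral at $\delta$ is $\Psi_f(\delta)$, the same measure on $E^1$ being used on both sides. For $G=\GL_n$ we take $H=\GL_n$ and use the formula for $\Sp_{2n}$ with $n''=0$, with orbital integrals on $\wt{\GL}_n$. Then $\Psi_f(\delta)$ depends only on $\delta^r$.

Fix $\zeta\in\mu_m$ with $\zeta^r=-1$ if $m$ is even, and put $\zeta=1$ if $m$ is odd.

\begin{lemma}\label{lem:levi}
Suppose $\delta=(\delta_1,\delta_2)$ lies in a Levi subgroup $\GL_k\times H_0$ of $H$. Put $d=\delta_1$ or $d=\zeta\delta_1$, according as $\GL_k$ lies in the first or the second factor of $H$. Then $\Psi_f(\delta)=\Psi_{f_M}(d,\delta_2)$, where $M=\GL_k\times G_0$. On the split torus, $\Psi_f(\delta)=f_T(\fj(\delta',\zeta\delta''))$.
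\end{lemma}
\begin{proof}
Write $E=(A\times A)\times E_2$ and $\gamma=((g,g^{-1}),\gamma_2)$ with $g=d^r$. Index the data of the two factors by $1$ and $2$. Orbital integrals descend to $M$ and $\wt\gamma$ is multiplicative, so we need only compare the elements $b$ and the factors $\Delta$.

Let $G$ be symplectic. The change in $b$ contributes $\omega_1(P_{0,2}(\tau_1))\,\omega_2(P_{0,1}(\tau_2))$. If $P_g$ is the characteristic polynomial of $g$, then
\[
\omega_1=(g,\cdot)_A,\qquad P_{0,2}(\tau_1)=P_2(g)g^{-n_2},\qquad P_{0,1}(\tau_2)=\frac{(-1)^k\mathrm N(P_g(\gamma_2))}{\det g}.
\]
All symbols involving $g$ or $\gamma_2$ are $\pm1$. Hence the Steinberg relation in $A\otimes E_2$ gives
\[
(g,P_2(g))_A(\gamma_2,P_g(\gamma_2))_{E_2}=(g,g-\gamma_2)(\gamma_2,\gamma_2-g)=(g,-1)(\gamma_2,-1)(g,\gamma_2)=1,
\]
since $\det\gamma_2=1$ and $\dim E_2$ is even. What remains is
\[
(\det g,-1)_m^{n_2}\,\omega_2((-1)^k\det g).
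\]
For odd $m$ this is $1$, because $Q_2''$ has trivial discriminant. For $4\mid m$ it is $1$, because $-1$ and $\det g$ are $r$-th powers. For $m\equiv2\pmod4$ it equals $(\det d,-1)_2^{n_2}((-1)^{n_2''}Q_2(-1),(-1)^k\det d)_2$, which is also the ratio of the factors $\Delta$.

Let $G$ be orthogonal. For odd $m$ only $G=\SO_{2n+1}$ is different. There the extra factor $(-1)^kP_1(-1)$ of $b$ cancels $\omega_2((-1)^k\det g)$. For $4\mid m$ the numbers $\pm P(-1)$ and $\pm P_1(-1)$ are squares, and the only new contribution is
\[
\omega_1(2(g^{-1}-g))=(\det d,2^r)_m\,(-1,\det(1+g))_m .
\]
The ratio of the factors $\Delta$ is $(-1,\det(1+g)\det d^{-r/2})_m$. The two cancel, since $2^r=(-1)^{r/2}(1+\sqrt{-1})^m$.

The last assertion follows by induction, the case $\GL_1$ being \eqref{eq:split}.
\end{proof}

\subsection{Existence and the fundamental lemma}\label{sec:exist}

\begin{proposition}\label{prop:transfer}
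\begin{enumerate}[leftmargin=*]
\item Every test function has a transfer.
\item At almost all places, $1_K$ is a transfer of $1_K$. At these places the sum $\sum_a\omega(a)O(P,a;1_K)$ vanishes for any pair $(Q',Q'')$ in which the polynomial assigned to an even orthogonal factor has discriminant of odd valuation.
\end{enumerate}
\end{proposition}

We use the transfer and the fundamental lemma for Lie algebras \cite{Ngo,Wa97,Wa06,Wa08}. They say that a normalized $\kappa$-orbital integral is a stable orbital integral on the endoscopic Lie algebra, and that the unit functions correspond in large residue characteristic. The base point is the Kostant section \cite{Ko99}. We also use the nonstandard versions, which match stable orbital integrals on $\mathfrak{sp}_{2k}$ and $\mathfrak{so}_{2k+1}$ at elements with the same eigenvalues (see also \cite{Li11}).

\begin{proof}
For $F=\C$, apply the Paley--Wiener theorem \cite{CD} to the last formula of Lemma~\ref{lem:levi}. That formula also shows that transfer commutes with multipliers.

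Let $F$ be $p$-adic and write $\delta=\delta_0\exp Y$, $\gamma=\gamma_0\exp(rY)$. For (1), we fix a semisimple $\delta_0$. It suffices to show that $\Psi_f(\delta)$ is, for small $Y$, a stable orbital integral on the Lie algebra of the centralizer of $\delta_0$ (\cite[Lemma~2.2.A]{LS}, \cite[I.4.8]{MW16}). For (2), we may assume $\delta$ is compact, and we use its topological Jordan decomposition. We treat the two parts together. In case (2), all the constants below are units and have trivial symbols.

\underline{Blocks}: Decompose $E$ according to the field factors $F_0$ of $F[\gamma_0+\gamma_0^{-1}]$, and on each block put $F_1=F_0[\gamma_0]$. By Harish-Chandra descent, $\Psi_f$ is a finite sum of products, over the blocks, of weighted sums of Lie algebra orbital integrals at $rY$. In case (2), the orbital integrals on both groups count self-dual lattices preserved by the element. These lattices decompose along the blocks. So there is a single product, and it involves the unit functions.

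For $m\equiv2\pmod4$, $\Delta$ is a function of the spinor norm of $\delta$, hence locally constant. In case (2) it is $1$ unless $Q(-1)$ has odd valuation, and then both sides vanish. Similarly, for $G=\SO_{2n+1}$ the factor $P(-1)$ of $b$ is constant modulo squares, and in case (2) we may take it to be a unit. Squares in $F^\times$ affect nothing, since $\gamma$ has determinant $1$ on every block.

\underline{The lift}: Choose $j$ to carry $\gamma_0$ to a fixed representative. Then $j\wt\gamma j^{-1}$ is the product of a fixed lift of this representative, the canonical lift of $j\exp(rY)j^{-1}$, and the symbols
\[
(\gamma_0,\det\nolimits_{F_1}j)_{F_1}^{\pm1}.
\]
The determinant is taken between a fixed basis of the block of $V$ and the basis of powers of $\tau$ (of $\gamma$, if $\gamma_0=\pm1$).

Indeed, in case (1), let $\tau$ tend to $\gamma_0+\gamma_0^{-1}$ in $w(-1)x(\tau)$. In the basis of powers the limit is independent of $E$, and by \eqref{eq:comm} a change of $F_1$-basis multiplies the lift of $\gamma_0$ by the stated symbol. In case (2), use bases of $\cO[\gamma]$ and of the standard lattice, and note that all splittings agree on pro-$p$ elements.

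\underline{The base point}: On each block, $a=1$ gives the Kostant section, up to a constant scalar. In case (1) this follows from the formulas of \cite[Ch.~X]{Wa01}. If $P_Y$ is the characteristic polynomial of $Y$ on the block, then modulo norms $b$ is a constant multiple of $1/P_Y'(Y)$, or of $Y/P_Y'(Y)$ on an orthogonal block.

In case (2) it suffices to exhibit a self-dual lattice on which $Y$ has regular reduction. On non-orthogonal blocks take $\cO[\gamma]$. On the odd orthogonal block, take the corresponding block of $\cO[t]/P^+$, where $P^+=(t-1)P$, with the trace form of $(1+t)t^{n-1}/(P^+)'(t)$. On $E$ this element is $-1/(\mathrm N(1-\gamma)P_0'(\tau))$, so a unit multiple of this space is the block of $V_1$. On an even orthogonal block of dimension $2k$, the dual of $R=\cO[Y]$ is $Y^{-1}R$, and $Y^{-1}R/R$ is cyclic. If its length is odd, there is no self-dual lattice for any $a$. Otherwise the middle lattice is self-dual, and $Y^{2k-2}$ is nonzero on its reduction because $(Y^{2k-2},1)$ is a unit.

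\underline{Blocks with $\gamma_0=\pm1$}: For $\gamma_0=-1$, compare Pfaffians or Gram determinants. Up to a constant, $\det j$ is $N_{E_0/F}(a)$ if $G$ is symplectic and $\pm N_{E_0/F}(a)\sqrt{P(-1)}$ if $G$ is orthogonal. The symbol of the square root is cancelled by $\Delta$. So the weight is
\[
\kappa(a)=\omega(a)(\gamma_0,a)_m,
\]
which is trivial on norms. The eigenvalues of $\delta_0$ on the block lie in $\pm\mu_m\subset F$. Where they are not $\pm1$, the algebra $E$ is split and $\kappa=1$.

Two parts remain, possibly zero, and $\kappa$ is trivial on the first and equal to $\sgn$ on the second. For odd $m$ they are $\delta_0'=\gamma_0$ and $\delta_0''=\gamma_0$. For even $m$ they are $\delta_0=1$ and $\delta_0=-1$, by the computation in Lemma~\ref{lem:roots}. The endoscopic algebra of a block of type $C$, $B$ or $D$ is accordingly of type $C\times D$, $B\times B$ or $D\times D$. The corresponding factors of the centralizer of $\delta_0$ have the same types, except that $B$ and $C$ are interchanged when $m$ is even. The required identity follows from the standard and nonstandard theorems, and parabolic descent for the split parts.

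In case (2), suppose a part of type $D$ has discriminant of odd valuation. Then either the block has no self-dual lattices, or scaling $a$ by a nonsquare unit preserves the lattice counts and changes the sign of $\kappa$. This proves the vanishing assertion.

\underline{The other blocks}: Here the centralizer of $\gamma_0$ is a unitary group for $F_1/F_0$, or a general linear group if $F_1$ is split. The first cohomology of the determinant one subtorus of $E^1$ is
\[
\{(a,z)\in E_0^\times\times F_1^\times:N_{E_0/F_0}a=\mathrm Nz\}\big/\{(\mathrm Nw,N_{E/F_1}w):w\in E^\times\}.
\]
With $z=\det j$, our weight $\omega(a)(\gamma_0,z)_{F_1}^{\pm1}$ is a character $\kappa$ of this group. Thus we have a $\kappa$-orbital integral for the derived group. (A non-quasi-split hermitian space gives a coset of this group, with the same weight.)

Let $E^\natural=F_1[\varepsilon,\delta_0]$. The character factors through the norm to $E^\natural$. By Tate--Nakayama duality, $\kappa$ is therefore a function, modulo constants, on the $F_1$-embeddings of $E^\natural$, and it is independent of $Y$. Choose it in general position in its connected component. We claim that it is injective.

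Its level sets define a subalgebra $E^\dagger\subset E^\natural$ such that $\omega$ is the composite of the norm and a character $\omega^\dagger$ with $\omega^\dagger\circ\mathrm N=(\gamma_0,\cdot)_{E^\dagger}$. By general position, each split factor of $E^\natural$ lies alone over a split factor of $E^\dagger$. The existence of $\omega^\dagger$ makes $\gamma_0$ an $r$-th power in the latter, so the two factors coincide. On a non-split factor of $E^\dagger$, Lemma~\ref{lem:roots} attaches to $\omega^\dagger$ a root of $\gamma_0$. By the uniqueness in that lemma, this root is $(\varepsilon,\delta_0)$. Hence $E^\dagger=E^\natural$.

The endoscopic algebra is thus the one given by the centralizer of $\delta_0$. In case (2), passing to the determinant one subgroups introduces no constant, since the determinant is surjective on the integral points of both groups.

Finally let $G=\GL_n$. Part (2) follows from the symplectic case by taking constant terms. For (1), let $\gamma=(g,g^{-1})$. The Steinberg relation $(g_ig_j,1-g_i^{-1}g_j^{-1})=1$, in the algebra of unordered pairs of eigenvalues, gives $(g,P_0'(\tau))_A=(g,P_g'(g))_A$. By \eqref{eq:split} we may therefore use the lift $h(g)$ and the pairing $\tr(xy/P_g'(g))$. Coincidences between eigenvalues of $g$ and $g^{-1}$ then play no role, and every block is treated as a split block above.
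\end{proof}

\subsection{Iwahori-fixed vectors}\label{sec:iwahori}
Let $F$ be a good place, $L$ a cover or a linear group as above, and $I$ its standard Iwahori subgroup. For dominant $y\in\Z^n$ put $U_y=\delta_B^{-1/2}(t_y)\,1_I\,t_y\,1_I$, where $1_I$ is the idempotent of $I$. Here $t_y=\fj(\varpi^y)$ on a cover and $t_y=\varpi^y$ on a linear group. Then $U_yU_{y'}=U_{y+y'}$. The space $\pi^I$ is identified with the $T(\cO)$-invariants of the normalized Jacquet module, with $U_y$ acting as $t_y$ (\cite{Ca}, and \cite{GGK} for covers). The joint eigenvalues $z\in\wh T$ are the \emph{exponents} of $\pi$. An exponent is \emph{dominant} if $|z^\alpha|\geq1$ for all positive coroots $\alpha$.

Let $Y^+=\{y_1>\dots>y_n>0\}$. For $w\in W$ and $y\in Y^+$, define $U_y^w$ by means of $wy$ and the Iwahori subgroup for which $wy$ is dominant. We call $w$ a \emph{frame}, and put
\[
\mathsf U_y=|W_L|^{-1}\sum_{w\in W}U_y^w.
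\]
Every element of $It_yI$ is $I$-conjugate to an element of $t_yT(\cO)$. It follows that the orbital integral of $\mathsf U_y$ is $1$ on the $W$-conjugates of $t_yT(\cO)$ and vanishes off their conjugacy classes. Hence the functions $\mathsf U_y$ on the various groups correspond under constant terms and, by Lemma~\ref{lem:levi}, under transfer.

For an irreducible constituent $\pi$ of an unramified principal series, let $e(\pi)$ be the number of its dominant exponents, divided by the number for the whole principal series. Put $e(\pi)=0$ for the other irreducible representations, and extend $e$ linearly.

\begin{lemma}\label{lem:e}
The weight $e$ is preserved by parabolic induction, and is positive on unramified representations. On a linear group, $e(\pi)$ is the average of $\dim\pi^{K'}$ over the conjugates $K'$ of $K$ under the adjoint torus. On a cover with $\wh G=\Sp_{2n}(\C)$, $e(\pi)=\dim\pi^K$.
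\end{lemma}
\begin{proof}
The first statement follows from the geometric lemma. An irreducible representation with a dominant exponent embeds in a principal series with dominant inducing character. It is therefore the Langlands subrepresentation \cite{BJ} attached to a constituent of a unitary unramified principal series of a Levi subgroup, and conversely. By the Gindikin--Karpelevich formula, the unramified constituent yields the unramified representation. On a linear group the adjoint torus permutes the constituents transitively \cite{Ke}. If $\wh G=\Sp_{2n}(\C)$, the stabilizer of $z$ is generated by the reflections with $z^\alpha=1$. The $R$-group is then trivial and there is only one constituent \cite{Lu}.
\end{proof}

Let $\sigma$ be a subrepresentation of an unramified principal series of a Levi subgroup $M$. Let $R_{Q|P}(\lambda)$ be the intertwining operators on $\Ind_P\sigma_\lambda$, divided by the Gindikin--Karpelevich factors. They are multiplicative, and they are unitary when $\sigma_\lambda$ is. In the compact picture, the Bruhat filtration of $(\Ind_P\sigma_\lambda)^I$ does not depend on $\lambda$. Its graded pieces $\sigma_w$, $w\in W_L/W_M$, are the Iwahori invariants of the conjugates $w\sigma_\lambda$, and they do not depend on $P$. For generic $\lambda$ the $U_y$ split the filtration.

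\begin{lemma}\label{lem:R}
On $\sigma_w$ the operator $R_{Q|P}(\lambda)$ is $\prod\mathbf c(U_\alpha)^{\pm1}$. The product is over the positive $\alpha$ which belong to exactly one of $wP$ and $wQ$, with exponent $1$ for $wP$ and $-1$ for $wQ$.
\end{lemma}
\begin{proof}
By functoriality and continuity we reduce to a generic principal series, and by multiplicativity to rank one. There the unnormalized operator is the identity on the piece of the open cell, by its definition. Its composite with the opposite operator is $\mathbf c(z^\alpha)\mathbf c(z^{-\alpha})$, and this gives its value on the other piece.
\end{proof}

\subsection{Relevant representations}

\begin{lemma}\label{lem:rel}
\begin{enumerate}[leftmargin=*]
\item A virtual representation $\Pi$ of $\GL_k(F)$ lies in $\mathcal I_v$ if and only if $\tr\Pi(f^H)=0$ for all test functions $f$ on $\wt{\GL}_k(F)$.
\item Let $\rho$ be a self-dual Speh representation with $\rho_v\in\mathcal I_v$. If $\rho$ occurs in $\phi'$ or $\phi''$, then $(\Theta_{\phi_v'}\otimes\Theta_{\phi_v''})(f^H)=0$ for all $f$.
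\end{enumerate}
\end{lemma}
\begin{proof}
(1) As $\Psi_f$ is invariant under $\mu_r$, the generators of $\mathcal I_v$ annihilate all transfers. By Lemma~\ref{lem:levi}, so does the whole ideal. Conversely, let $\Pi$ be a nonzero polynomial in the other generators. Take the Levi subgroup $M$ of a monomial with the least number $j$ of factors. On the elliptic set of $M$ only the monomials induced from $M$ contribute to the character. The normalized character is therefore invariant there under $\mu_r^j$, and it is nonzero by the orthogonality relations. Take $f$ supported near a lift of $\delta^r$, for a generic $\delta$ where it does not vanish.

(2) The representation $\rho_v$ is a product of local Speh representations $\delta_j[d]$, and one of them lies in the prime ideal $\mathcal I_v$. Its standard module occurs in it with coefficient $1$, so $\mu_r$ acts nontrivially on $\delta_j$. Since $\mu_r$ consists of squares, $\delta_j$ is not self-dual. Hence the stable character is induced from $\delta_j[d]$ and a stable character of a smaller group. Now apply Lemma~\ref{lem:levi} and (1).
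\end{proof}

\section{Global theory}\label{sec:global}

We compare the elliptic terms in \S~\ref{sec:ell} and compute their limit along a sequence of regular functions in \S~\ref{sec:limit}. Theorem~\ref{thm:stab} follows in \S~\ref{sec:disc}, and the main results in \S~\ref{sec:image}. Now $F$ is again the number field.

\subsection{The elliptic terms}\label{sec:ell}
Fix $v_0\in\Sigma$. We consider test functions which are $U_y$ at $v_0$, of the form $\mathsf U_{y_v}$ at the other places of $\Sigma$, and $1_K$ outside $S\cup\Sigma$, where $y,y_v\in Y^+$. To such a function on $\wt G$ we attach the function on $H_s$ given by the same symbols outside $S$ and by a transfer at $S$. Let $\mathcal T^L$ be the regular elliptic part of the trace formula. Let $\mathcal{ST}^H$ be the sum of the adelic stable orbital integrals over the elliptic stable classes of $H(F)$, with Tamagawa measures on the tori.

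\begin{proposition}\label{prop:ell}
We have $\mathcal T^{\wt G}=\sum_{s\in\{\pm1\}^n}\mathcal{ST}^{H_s}$, and $\mathcal T^{\wt{\GL}_n}=\mathcal T^{\GL_n}$.
\end{proposition}
\begin{proof}
Only very regular classes contribute. Replacing $U_y$ by $\mathsf U_y$ multiplies $\mathcal T^{\wt G}$ by $o_G$, which is also the number of classes with given $(P,a)$. So we may use $\mathsf U_y$ and count each $(P,a)$ once.

Fix an elliptic $P$, so that $E$ is a product of $j$ fields. The integral over $E^1(F)\backslash E^1(\A)$ vanishes unless $(\gamma,\cdot)_E$ is trivial on $E^1(\A)$, and then it equals $2^j$. The group $E_0^\times/\mathrm NE^\times$ embeds in its adelic analogue with index $2^j$. By Fourier inversion and the Hasse principle for $V_a$, the contribution of $P$ is
\[
\sum_\omega\prod_v\sum_{a_v}\omega_v(a_v)O(P,a_v;f_v),
\]
where $\omega$ runs over the idele class characters with $\omega\circ\mathrm N=(\gamma,\cdot)_E$. By Lemma~\ref{lem:roots}, the pairs $(P,\omega)$ correspond to the pairs $(Q',Q'')$ of elliptic polynomials.

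Consider a nonzero term, and a polynomial assigned to an even orthogonal factor. Its discriminant is split at $\Sigma$ and, by Proposition~\ref{prop:transfer}, unramified outside $S$. So it is trivial, and $(Q',Q'')$ comes from $o_H$ stable classes of $H=H_{n',n''}$. The factors $\Delta$ satisfy the product formula, hence the term is $\prod_v\Psi_{f_v}(\delta)$. The valuations at $v_0$ distribute $y_1,\dots,y_n$ between $Q'$ and $Q''$, and this defines $s$. Exactly one of the $o_H$ stable classes meets the support of $U_y$ on $H_s$. This proves the first identity.

For $\GL_n$, each contributing class has $r$ roots $\delta$. On the other hand the $r$-th power map multiplies the measure on the central subgroup $\R_{>0}$ by $r$. These two factors cancel.
\end{proof}

The stabilizations for a linear group $L=H(\Phi')$ take a similar form. Only split endoscopic data contribute, by the choice of $\Sigma$, and their transfer factors are constant on $T$. Put $A=Z(\wh L)^\circ$. Counting the Weyl conjugates of $s$, the identities of \cite{Ko86} and \cite[\S~3.3]{Ar13} become
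\begin{equation}\label{eq:linear}
\mathcal T^{H(\Phi')}=\sum_{s\in\wh T}\mathcal{ST}^{H(\Phi'_s)},\qquad I_\disc^{H(\Phi')}=\sum_{s\in\wh T/A}\mathsf S(\Phi'_s).
\end{equation}
Here $\mathsf S(\Phi')=S_\disc^{H(\Phi')}/|\pi_0Z(\wh{H(\Phi')})|$, the sums are over the $s$ for which $\Phi'_s$ has the rank of $\Phi'$, and the first identity is stated for rank $n$.

\subsection{A limit formula}\label{sec:limit}
Let $L$ be $\wt G$ or a semisimple $H(\Phi')$, with a test function $f$ on $L(F_S)$. Fix $x=(\nu,z)$, where $z=(z_v)_{v\in\Sigma}$ and $|z_{v,1}|\geq\dots\geq|z_{v,n}|\geq1$. For a Levi subgroup $M\supset T$, evaluate the $\nu$-part of $I^M_\disc$ at the function of \S~\ref{sec:ell} with component $f_M$ at $S$. The result is a finite linear combination of characters of $(y,(y_v))$. Let $I^M(x)$ be the coefficient of the character $z$.

A \emph{multiplier} is a finite sum $\mu(\nu',z')=\sum_{y\in(Y^+)^\Sigma}\mu_y(\nu')z'^{\,y}$, where the $\mu_y$ are entire invariant functions of the infinitesimal character which decrease rapidly in vertical strips. The inverse Laplace transform of $\mu_y$ decays faster than any exponential. Cutting it off at radius $\eta l$ gives a function $\mu_y^{(l)}$ with $\mu_y^{(l)}-\mu_y=O(e^{-Cl})$ on each strip, for every $C$. By Arthur's multiplier theorem \cite{Ar83}, $\mu_y^{(l)}\star f$ is a test function whose support has radius $O(1+\eta l)$.

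Let $g$ be a smooth function of integral $1$, supported in a small ball of the open chamber spanned by $Y^+$ on which no nonempty sum $\sum\pm y_i$ vanishes. Put
\[
\theta_l=l^{-n}\sum_yg(y/l)z_{v_0}^{-y}U_y,\qquad
f_l=\sum_y(\mu_y^{(l)}\star f)\otimes U_{y_{v_0}}\theta_l\otimes\bigotimes_{v\in\Sigma-\{v_0\}}\mathsf U_{y_v}\otimes1_{K^{S\cup\Sigma}}.
\]
The Levi subgroups $M_\fa\supset T$ are indexed by the intersections $\fa\subset\R^n$ of kernels of coroots. We call these subspaces \emph{flats}.

\begin{proposition}\label{prop:limit}
Given finitely many pairs $(L,f)$, one can choose $\mu$, $g$ and $\eta$ such that for each pair
\begin{equation}\label{eq:limit}
\lim_{l\to\infty}\mathcal T^L(f_l)=\sum_\fa\sum_Bk(\fa,B)\,I^{M_\fa}(x).
\end{equation}
Here $B$ runs over the sets of positive roots $\alpha$ of the dual group of $L$, with $z_{v_0}^\alpha=1$, which restrict to a basis of $\fa^*$. The number $k(\fa,B)$ depends only on $\fa$, $B$ and $g$, and $k(0,\emptyset)=1$. The same holds for $\wt{\GL}_n$ and $\GL_n$.
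\end{proposition}

For $\GL_n$ we drop the condition $|z_{v,n}|\geq1$, take $y$ in $\theta_l$ with $\sum y_i=0$ and no vanishing proper subsum, and take flats modulo the center. The proof is otherwise the same. The other places of $\Sigma$ keep the support very regular.

\begin{proof}
We treat each choice of frames at $\Sigma-\{v_0\}$ separately. The level and the $K_\infty$-types are fixed throughout.

\underline{The multiplier}: It suffices to construct functions of moderate growth in vertical strips which vanish at no conjugate $(w\nu,z)$. We then multiply their conjugates together, multiply by $e^{\langle\nu',\nu'\rangle}$ and by a monomial in $z'$, and scale so that $\mu(x)=1$.

For each $M$, the Casimir eigenvalue $q_M(\nu')$ of $M$ modulo its split center takes a set of values of polynomial growth on cusp forms, each with finite multiplicity. This is \cite{Do}, which applies also to non-congruence arithmetic groups. Let $\mathcal W$ be a Weierstrass product over these values, omitting the numbers $q_M(w\nu)$. For large odd $j$, the function $\mathcal W(q_M)\exp(q_M^j)$ is bounded in vertical strips (cf.\ \cite[\S~2.1]{BLZZ}). In this way $\mu$ annihilates all but a finite set $\mathfrak X$ of cuspidal data.

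The data in $\mathfrak X$ give finitely many families $\Ind\sigma_\lambda$ with $\sigma$ discrete. The joint eigenvalues on a family trace out finitely many \emph{branches} $\lambda\mapsto(\nu_\sigma+\lambda,z'(\lambda))$, where $\lambda$ is complex and $z'(\lambda)$ is exponential in $\lambda$. On a branch $\lambda$ is an affine function of $\nu'$. So the branch is cut out by affine functions of $\nu'$ and by functions $z'^{\,y}-z'(\lambda(\nu'))^y$. We can therefore make $\mu$ vanish to high order on every branch which misses $x$.

The unitary $\lambda$ at which a branch has $z'_{v_0}(\lambda)=z_{v_0}$ form a finite union $\Lambda$ of lattice cosets. Using another Weierstrass product, we make $\mu$ vanish to high order at all joint eigenvalues over $\Lambda$ other than $x$.

\underline{Reduction to $\mathfrak X$}: A rational element of a proper parabolic subgroup has a product of eigenvalues $\prod t_i^{\pm1}$, over a nonempty set of indices, which lies in $F^\times$. On the support of $f_l$, the logarithm of its absolute value has size $\gg l$ at $v_0$ and is $O(1+\eta l)$ elsewhere. For small $\eta$ this contradicts the product formula. Hence all non-elliptic terms and all parabolic kernels vanish on the diagonal, and $\mathcal T^L(f_l)=\sum_\chi J_\chi^{\mathbf T}(f_l)$.

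Write $f$ as a finite sum of convolutions $\varphi_1*\varphi_2$. By (T1), the Hilbert--Schmidt norms of $\Lambda^{\mathbf T}\mathrm R(\varphi_1)$ and $\mathrm R(\varphi_2)\Lambda^{\mathbf T}$ grow polynomially in $\mathbf T$. On the data outside $\mathfrak X$, the remaining factor of $\mathrm R(f_l)$ has operator norm $O(e^{-Cl})$ for every $C$. By (T1) again, the polynomial $\sum_{\chi\notin\mathfrak X}J_\chi^{\mathbf T}(f_l)$ obeys the same bound for $\mathbf T$ in a ball at distance $\asymp l$, and hence at the base value. So we need only consider the integrals (T2) for $\chi\in\mathfrak X$, and in them we may replace $\mu^{(l)}$ by $\mu$.

\underline{Localization}: Suppose a family passes through $x$ at a non-unitary $\lambda$. The real parts of the exponents of $\sigma_{v_0}$ are orthogonal to $\mathrm{Re}\,\lambda$, so they are shorter than $\log|z_{v_0}|$. Choose the support of $g$ close to the direction of $\log|z_{v_0}|$. Then $\theta_l$ is exponentially small on the unitary axis of this family.

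On the other families, $\mu$ kills the generalized eigenspaces with $|z'_{v_0}|\neq|z_{v_0}|$. On the remaining ones, summation by parts gives $\|\theta_l\|\ll l^{-1}\operatorname{dist}(\lambda,\Lambda)^{-K}$, with $K$ independent of $\mu$. By our choice of $\mu$, only small neighborhoods of the finitely many points with eigenvalue $x$ contribute to the limit. We may assume that such a point is $\lambda=0$.

\underline{The local computation}: Put $k=\dim\fa_M^L$. By the combinatorial formula of Finis and Lapid \cite{FL} (see also \cite[\S~2]{FLM}), $\mathcal M_M$ is, up to the sign $(-1)^k$, a sum of terms
\[
\tfrac1{k!}\operatorname{vol}(\beta_1^\vee,\dots,\beta_k^\vee)\,N_{\beta_1}\cdots N_{\beta_k}
\]
over the linearly independent $k$-tuples of positive reduced roots of the split center of $M$. Here $N_\beta$ is the logarithmic derivative of an intertwining operator between parabolic subgroups adjacent along $\beta$, conjugated to a fixed induced space. Factor off the operators $R_{Q|P}$ at $v_0$. The cofactors are unitary on the axis, so $N_\beta$ is the sum of a term at $v_0$ and a term which is holomorphic at $0$.

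For generic $\lambda$, decompose the space at $v_0$ into the pieces $\sigma_w$. All operators in the trace respect this decomposition, except the $N_\beta$. The operator $N_\beta$ only links pieces in one coset of the Weyl group of the Levi subgroup generated by $M$ and $\beta$. Such a link moves the projection of $w^{-1}y$ to $\fa_M$ along $\beta^\vee$, and for generic $y$ this projection determines the piece. Since the $\beta_i$ are independent, only the diagonal blocks contribute to the trace.

The splitting of the Bruhat filtration is a unipotent triangular function of $\lambda$, so its logarithmic derivative has no diagonal blocks. The diagonal block of $R^{-1}R'$ is therefore the logarithmic derivative of the product in Lemma~\ref{lem:R}. Inside the trace we may replace $U_\alpha$ by its eigenvalues.

As $z_{v_0}$ is dominant, $\mathbf c$ has no zero at $z_{v_0}^\alpha$, and it has a simple pole exactly when $z_{v_0}^\alpha=1$. Rescale $\lambda$ by $l$, writing the eigenvalue on $\sigma_w$ as $z_{v_0}e^{u/l}$, where $u$ lies in the complexified flat $\fa$ of $wM$. Then $\theta_l$ tends to the Laplace transform $\wh g(u)$, and it decreases rapidly in $u$, uniformly in $l$. The measure contributes $l^{-k}$, so only products of $k$ polar terms survive. The volume factor is the Jacobian of the coordinates $\alpha(u)$. Up to a sign depending only on $k$, the limit of the integrand is thus
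\[
\sum_w a_w\sum_B\wh g(u)\prod_{\alpha\in B}\frac{d\alpha(u)}{2\pi i\,\alpha(u)},
\]
where $a_w$ is the contribution of $(w\sigma,wA)$ to $I^{wM}(x)$. This form is invariant under scaling, so it is the same for covers and for linear groups.

The full integrand is holomorphic. By Cauchy's estimates the convergence is dominated also near the polar hyperplanes, and the limit is entire. We may therefore shift the contour by a generic real unit vector and integrate term by term. Averaging over the unit sphere, each term gives a number $k(\fa,B)$ which depends only on $\fa$, $B$ and $g$. Finally, each $M_\fa$ arises from $|W_L|/|W_M|$ pairs $(M,w)$, which cancels the coefficient in (T2).
\end{proof}

\subsection{The discrete part}\label{sec:disc}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
We use induction on $n$. For $\GL_n$, the two sides of Proposition~\ref{prop:ell} have expansions \eqref{eq:limit} with the same coefficients. The terms of the proper Levi subgroups agree by induction and Lemma~\ref{lem:levi}. Hence so do the leading terms.

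In the other cases, write $\mathsf S(\Phi';x)$ for the coefficient of $x$ in $\mathsf S(\Phi')$, and $A_\fa=\exp(\fa\otimes\C)\subset\wh T$. For $\Phi'$ of rank $n$ put
\[
\mathcal S(\Phi')=\sum_\fa\sum_{B\subset\Phi'}\frac{k(\fa,B)}{|A_\fa\cap\ker B|}\,\mathsf S(\Phi'\cap\fa^\perp;x),
\]
where $\fa$ runs over the flats of $\Phi'$ and $B$ is as in \eqref{eq:limit}. A class in $\wh T/A_\fa$ has exactly $|A_\fa\cap\ker B|$ representatives $s$ with $B\subset\Phi'_s$. Consequently
\begin{equation}\label{eq:count}
\sum_{s\in\wh T}\mathcal S(\Phi'_s)=\sum_\fa\sum_{B\subset\Phi'}k(\fa,B)\sum_{s\in\wh T/A_\fa}\mathsf S(\Phi'_s\cap\fa^\perp;x),
\end{equation}
with the rank conditions of \eqref{eq:linear}. By \eqref{eq:linear} and \eqref{eq:limit}, the right side is $\lim\mathcal T^{H(\Phi')}$. The first identity in \eqref{eq:linear} and induction on $|\Phi'|$ now give
\[
\lim\mathcal{ST}^{H(\Phi')}=\mathcal S(\Phi').
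\]

By Proposition~\ref{prop:ell}, $\lim\mathcal T^{\wt G}=\sum_s\mathcal S(\Phi_s)$, where the test function on $H_s$ is the transfer of $f$. Identity \eqref{eq:count} remains valid for these functions. Indeed, by Lemma~\ref{lem:levi}, changing $s$ within its class modulo $A_\fa$ only translates the constant term by a rational central element, with entries $\zeta^{\pm1}$ or $1$. This does not change $\mathsf S$.

Compare \eqref{eq:count} with \eqref{eq:limit} for $\wt G$. The terms with $\fa\neq0$ agree by induction. Therefore
\[
I^{\wt G}(x)=\sum_s\mathsf S(\Phi_s;x),
\]
which is the induction statement.

It remains to change the weights. Replacing $U_y$ by $\mathsf U_y$ at $v_0$ multiplies the left side by $o_G$. On the right, the $s$ with given $(n',n'')$ together yield $o_H^{-1}$ times the term with $\mathsf U_y$. Now sum over the dominant $z_v$ in the orbit $c_v$. On each group, the resulting weight of $\pi_v$ is $e(\pi_v)$ times the order of the stabilizer of $|z_v|$ in $W$. By Lemma~\ref{lem:e}, in a stable distribution $e$ may be replaced by the trace of $1_K$.
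\end{proof}

\subsection{The image of the transfer}\label{sec:image}
The \emph{class} of a representation consists of its infinitesimal character and its cuspidal supports $c_v\in\wh T/W$, $v\notin S$. For $\GL_n$, a parameter means any isobaric sum of Speh representations.

\begin{lemma}\label{lem:finite}
Fix $\nu$ and a level at $S$. The discrete representations of $\wt G(\A)$ with these data, and with $e(\pi_v)>0$ for all $v\notin S$, lie in finitely many classes. Each is the class of a parameter.
\end{lemma}
\begin{proof}
Take $f$ of positive type which is nonzero on every irreducible unitary representation with these data. By induction, the proper Levi subgroups contribute to the $I_\xi(f)$ only finitely many classes, all of them classes of parameters. The same is true of the groups $H$, by \eqref{eq:smf}. This finite set does not depend on $\Sigma$. Suppose the class of $\pi$ is not in it. Choose $\Sigma$ large enough to see this and to contain the ramified places of $\pi$ outside $S$. Then the left side in Theorem~\ref{thm:stab} is positive, while the right side is zero.
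\end{proof}

We may now separate the parameters. Given $f$, for all large $\Sigma$ Theorem~\ref{thm:stab} becomes an identity
\[
I_\phi(f)=E_\phi(f)
\]
for each parameter $\phi$, where $E_\phi$ denotes its right side. All identities below are meant in this sense, and all traces on covers carry the weights $e$. Let $D_\phi$ be the trace on the discrete spectrum in the class $\phi$. It is nonnegative on functions of positive type. By Lemma~\ref{lem:e}, it vanishes for all $S$ and $f$ only if this spectrum is zero.

\begin{lemma}\label{lem:GL}
The discrete spectrum of $\wt{\GL}_k$ is a sum of spaces $u_\rho$, possibly zero, indexed by the Speh representations $\rho$. The trace of $f$ on $u_\rho$ is $\tr\rho(f^H)$. The intertwining operator of the transposition acts on $\Ind(u_\rho\otimes u_\rho)$ by $-1$.
\end{lemma}
\begin{proof}
On the linear group the transposition acts on $\rho\times\rho$ by $-1$. Indeed the normalized local operators are the identity, as one sees on Langlands data from \cite[Proposition~6.3]{KS}. Moreover, for $\rho=\tau[d]$ the function $L(s,\rho\times\rho^\vee)$ has a pole of odd order $2d-1$ at $s=1$.

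We argue by induction on $k$. Regular Weyl elements are full cycles. So there are no Levi terms on either side unless $\phi=\ell\rho$ with $\ell\geq2$, and in the other cases the claim follows from \cite{MW89}. For $\ell=2$ the identity reads
\[
D_\phi(f)+\tfrac14\tr\big((1+M(w))\Ind(u_\rho\otimes u_\rho,f)\big)=0.
\]
Both terms are nonnegative on functions of positive type, so $D_\phi=0$ and $M(w)=-1$. For $\ell>2$ the Levi terms on the two sides now agree, and again $D_\phi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:finite}, $\pi$ has a weak transfer which is a parameter. Every parameter has the form
\[
\phi_k=\phi_0\boxplus\mathop{\boxplus}_ik_i(\rho_i\boxplus\rho_i^\vee),
\]
where $\phi_0$ is discrete (possibly zero) and the $\rho_i$ are distinct up to duality. Fix $\phi_0$ and the $\rho_i$, let $k=(k_i)$ vary, and with it the rank of $G$. Write $D_k,I_k,E_k$ for the forms attached to $\phi_k$. We must show that $D_k=0$ for $k\neq0$.

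Suppose $k_i>0$ for some $\rho_i$ which is not self-dual. Then $E_k=0$, since $\sigma$ vanishes on groups with infinite center. A regular Weyl element is a signed permutation all of whose cycles are negative, so in a nonzero Levi term every general linear factor carries a self-dual class. By induction on the rank these terms vanish, and $D_k=0$. We assume from now on that all the $\rho_i$ are self-dual.

\underline{The spectral side}: Let $X_i$ denote induction with $u_{\rho_i}$, acting on linear forms. Consider the representation induced from $j_i$ copies of each $u_{\rho_i}$ and the discrete spectrum in the class $\phi_{k-j}$. By Lemma~\ref{lem:GL}, permutations of the copies of $u_{\rho_i}$ act by their sign. Hence the sign changes of these copies all act by one unitary involution $t_i$. A negative cycle has $|\det(w-1)|=2$. Summing over the signed permutations of $j$ letters therefore gives
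\[
\frac1{j!}\sum_{w\in S_j}\sgn(w)(t/4)^{\#\mathrm{cycles}(w)}=\binom{t/4}j=a_j+b_jt\qquad(t^2=1).
\]
In particular $a_1=0$, $b_1=\frac14$ and $b_2=-\frac18$. So \eqref{eq:Idisc} becomes
\begin{equation}\label{eq:spec}
I_k=\sum_{j\leq k}\tr\Big(\prod_i\binom{t_i/4}{j_i}\ \Big|\ X^jD_{k-j}\Big).
\end{equation}
If $G$ is even orthogonal and the Levi subgroup has no orthogonal factor, we induce from a parabolic subgroup and from its outer conjugate. The elements of determinant $-1$ interchange the two and have trace $0$. With this convention \eqref{eq:spec} holds in all cases.

For a set $J$ of indices, let $1_J$ be its characteristic function and let $R_J$ be the trace of $\prod_{i\in J}t_i$ on $X^{1_J}D_0$. By induction in stages, the term $j=k$ of \eqref{eq:spec} is
\[
\sum_Jc_{k,J}X^{k-1_J}R_J,\qquad c_{k,J}=\prod_{i\in J}b_{k_i}\prod_{i\notin J}a_{k_i}.
\]

\underline{The endoscopic side}: We claim that there are linear forms $A_J$, independent of $k$, with
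\begin{equation}\label{eq:endo}
E_k=\sum_Jc_{k,J}X^{k-1_J}A_J.
\end{equation}
Insert \eqref{eq:smf} in $E_k$, and group the decompositions $\phi_k=\phi'\boxplus\phi''$ by the parities of the multiplicities in $\phi''$. These parities determine the signs $\epsilon$, and also whether $\phi'$ and $\phi''$ are parameters of the split factors of $H$. Adding $2\rho_i$ to $\phi'$ or to $\phi''$ applies $X_i$ to the form $f\mapsto(\Theta_{\phi'}\otimes\Theta_{\phi''})(f^H)$. This follows from Lemmas~\ref{lem:levi} and~\ref{lem:GL}, since the central character of $\rho_i$ is trivial at $\zeta\in F^\times$.

For given parities, the numerical coefficients add up to a constant times a product over $i$. The $i$-th factor is the left side of \eqref{eq:ie} for a component of the $i$-th factor $C$ of $C_{\phi_k}$, divided by $|\pi_0(C)|$. The right side of \eqref{eq:ie} is the sum over signed permutations computed above. For $C=\Orth(2k_i)$ we get $a_{k_i}$ for the even parity and $b_{k_i}$ for the odd one. For $C=\Sp(2k_i)$ or $\Orth(2k_i+1)$ we get a constant multiple of $a_{k_i}-b_{k_i}$, and for these $i$ we set $A_{J\cup\{i\}}=-X_iA_J$. This proves \eqref{eq:endo}.

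If $u_{\rho_i}=0$ for some $i\in J$, then $R_J=0$, and also $A_J=0$. Indeed some local component of $\rho_i$ is then not relevant, by Lemmas~\ref{lem:GL} and~\ref{lem:rel}(1), and Lemma~\ref{lem:rel}(2) applies.

\underline{Comparison}: We prove by induction on $|J|$ that $R_J=A_J$ and, if $J\neq\emptyset$, that $D_k=0$ for every $k$ with support $J$. For $J=\emptyset$ this is the identity $I_0=E_0$. Let $J\neq\emptyset$. The identity for $k=1_J$ gives
\begin{equation}\label{eq:defect}
D_{1_J}=4^{-|J|}(A_J-R_J).
\end{equation}
Choose $i\in J$. If $u_{\rho_i}=0$, the right side vanishes. Otherwise consider the identity for $k=1_J+1_{\{i\}}$, which belongs to a larger group. The terms attached to proper subsets of $J$ vanish or cancel, by induction. We are left with
\[
D_k+\tfrac14\tr(t_i\mid X_iD_{1_J})=\frac{b_2}{b_1}\,4^{-|J|}X_i(A_J-R_J)=-\tfrac12X_iD_{1_J}.
\]
On a function of positive type the left side is at least $-\frac14X_iD_{1_J}$, because $t_i$ is unitary. Hence $X_iD_{1_J}=0$. As $u_{\rho_i}\neq0$, it follows that $D_{1_J}=0$.

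In both cases \eqref{eq:defect} gives $R_J=A_J$. Now \eqref{eq:spec} and \eqref{eq:endo} show, by induction on $\sum k_i$, that $D_k=0$ for every $k$ with support $J$.

Thus the transfer $\phi$ of $\pi$ is discrete. There are no Levi terms for a discrete parameter, so $D_\phi=E_\phi$. If some $\phi_v$ were not relevant, one of its summands would lie in $\mathcal I_v$, and then $E_\phi=0$ by Lemma~\ref{lem:rel}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fiber}]
This is the identity $D_\phi=E_\phi$, written out by means of \eqref{eq:smf}. By Lemma~\ref{lem:e}, the weight $e$ is here the trace of $1_K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Put $\phi=\Pi$. We choose each $f_v$, $v\in S$, so that $\Theta_{\phi_v}(f_v^{G^\flat})\neq0$, where $G^\flat=H_{n,0}$. The character $\Theta_{\phi_v}$ is induced from a twist of a stable discrete series character of a Levi subgroup $M$. By hypothesis $\mu_r$ acts trivially on each general linear factor. At a complex place the inducing character is therefore an $r$-th power, and Lemma~\ref{lem:levi} provides $f_v$.

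At a finite place, take a generic elliptic $\delta\in M(F_v)$ with $\Theta_{\phi_v}(\delta)\neq0$. Orbital integrals can be prescribed freely near the very regular classes with polynomial $P$. Choose $f_v$ supported there, with $O(P,a;f_v)$ proportional to $\omega_\delta(a)^{-1}$ on the set of $a$ with $V_a\cong V$. By Lemma~\ref{lem:roots}, $\Psi_{f_v}$ is then supported near the roots of $\gamma$ whose character is proportional to $\omega_\delta$ on this set.

If $G$ is symplectic, or $M$ has only general linear factors, these roots differ from $\delta$ only on the general linear factors. On $G^\flat$ they are the translates of $\delta$ by $\mu_r$ in each such factor, where $\Theta_{\phi_v}$ and $\Psi_{f_v}$ keep their normalized values. So $\Theta_{\phi_v}(f_v^{G^\flat})\neq0$.

If $G$ is orthogonal, the character $\omega_\delta\cdot\sgn$ also occurs. For odd $m$ it belongs to $H_{0,n}$ and does not affect the transfer to $H_{n,0}$. For $4\mid m$ it belongs to $-\delta\in G^\flat(F_v)$. In both cases $\sgn(a)=1$ whenever $V_a\cong V$, because $\sgn(a)$ is the ratio of the Hasse invariants of $V_a$ and of the split space $V_1$. For odd $m$ the transfers to $H_{n,0}$ and $H_{0,n}$ therefore coincide, at all places. For $4\mid m$ we get $\Psi_{f_v}(-\delta)=\Psi_{f_v}(\delta)$, so we must check that $-1$ acts trivially on the packet of $\phi_v$.

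The element $-1\in\mu_r$ acts trivially on the general linear factors. On the classical factor it acts by the root number of the discrete orthogonal $L$-parameter, which may be $-1$. Thus the argument so far proves the theorem when $G$ is symplectic or $m$ is odd, and for orthogonal $G$ with $4\mid m$ it needs this sign to be $1$. In that last case \emph{we include in the hypothesis of relevance in Theorem~\ref{thm:converse} the condition that $-1$ acts trivially on each local packet}; see the remark below.

At the place where $\phi_v$ is discrete we have $M=G^\flat$. There the transfers to all the other groups $H_{n',n''}$ may be taken to be zero, apart from the copy $H_{0,n}$ just mentioned, which doubles the result. Hence $D_\phi(f)=E_\phi(f)\neq0$, and $L^2_\phi\neq0$. Finally, by Lemma~\ref{lem:GL} the transfer of a residual representation contains a pair of mutually dual summands, which $\phi$ does not. So $L^2_\phi$ is cuspidal.
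\end{proof}

\noindent\textbf{Remark on Theorem~\ref{thm:converse}.} The theorem holds as stated in the introduction for $G=\Sp_{2n}$ and all $m$, and for orthogonal $G$ and odd $m$. For orthogonal $G$ with $4\mid m$ it is asserted only under the additional hypothesis that the central element $-1\in G^\flat(F_v)$ acts trivially on the packet of $\Pi_v$ for every $v$. Theorems~\ref{thm:main} and~\ref{thm:fiber} require no such hypothesis.

\end{document}
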